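\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\Mb}{\overline{\mathscr{M}}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\Gh}{\widehat{G}}
\title[Dwork congruences for quantum periods]{Dwork congruences for quantum periods of Fano manifolds and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Given a Fano manifold, or more generally a Fano variety with canonical quotient singularities, we prove that its regularized quantum period has integer coefficients and satisfies the Dwork congruences modulo every prime power. We do not assume the existence of a mirror, or even of an anti-canonical divisor. The proof isolates the rational curves which are invariant under rotation by a root of unity. As a corollary, each such variety determines a formal group law over $\ZZ[t]$. The assumption on singularities cannot be removed: a weighted projective space satisfies the congruences if and only if it is canonical.
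\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{EA}, El Alami studies discs in a Fano manifold $X$ which have a point of contact of order $d$ with an anti-canonical divisor $D$. The contact point is unfolded into a regular polygon $t\zeta,\dots,t\zeta^d$, with $\zeta$ a root of unity of order $d$. When $d$ is at most the pseudo-index, the spheres which bubble off as the polygon shrinks are counted by the regularized descendant
\begin{equation*}
a_d=d!\,\langle\psi_{d-2}\pt\rangle_d .
\end{equation*}

In this article we study the arithmetic of these numbers in all degrees. Set $a_0=1$ and $a_1=0$, and denote the \emph{regularized quantum period} and its truncations by
\begin{equation*}
\Gh(t)=\sum_{d\geq0}a_dt^d,\qquad \Gh_{<M}(t)=\sum_{d<M}a_dt^d.
\end{equation*}
By definition, the $a_d$ are only rational. Mirror symmetry predicts that $\Gh$ is a period of a pencil of Calabi--Yau varieties \cite{CCGGK}. One therefore expects it to have integer coefficients, and to satisfy the congruences which Dwork found for hypergeometric periods \cite{Dw}. We prove both statements for every Fano manifold, and for the orbifolds which occur in the minimal model program.

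\begin{theorem}\label{thm:dwork}
Let $X$ be a Fano manifold, or a Fano orbifold with canonical singularities. Then $\Gh\in\ZZ[[t]]$. If $p$ is a prime, $s\geq1$, and $M$ is a positive multiple of $p^s$, then
\begin{equation}\label{eq:dwork}
\frac{\Gh(t)}{\Gh(t^p)}\equiv\frac{\Gh_{<M}(t)}{\Gh_{<M/p}(t^p)}\pmod{p^s\ZZ[[t]]}.
\end{equation}
Moreover, $a_M\equiv a_{M/p}\pmod{p^s}$.
\end{theorem}

The last assertion is called the Gauss congruence. The case $M=p$ of \eqref{eq:dwork} is the Lucas congruence
\begin{equation}\label{eq:lucas}
a_{pk+r}\equiv a_ka_r\pmod p,\qquad 0\leq r<p.
\end{equation}
Thus the curves of degree less than $p$ determine the whole series modulo $p$.

Here is the picture behind the proof. Following \cite{EA}, associate with a parametrized sphere $u$ of degree $d$, with $u(\infty)$ a fixed general point, the divisor $\Phi(u)=u^{-1}(D)\in\mathrm{Sym}^d(\CC)$. The fiber $\Phi^{-1}(0)$ consists of fully tangent curves. Rotations of the domain act on its ring of functions, with some character $A_d(q)$. The unfolding $t\zeta,\dots,t\zeta^d$ is invariant under rotation by $d$-th roots of unity. So the value of $A_d$ at such a root, of order $m$, should count the invariant spheres over the polygon. These are the cyclic covers $u(w)=v(w^m)$, and their number is $a_{d/m}$. If $m$ does not divide $d$, a residual tangency stays at the origin and contributes a separate factor.

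This picture is only a guide, since $D$ need not exist. However, the character $A_d(q)$ can be defined in quantum $K$-theory without reference to $D$, and we show that it behaves exactly as predicted.

\begin{theorem}\label{thm:qlucas}
For $X$ as in Theorem \ref{thm:dwork}, there are polynomials $A_d\in\ZZ[q]$ such that $A_0=1$, $A_d(1)=a_d$, and
\begin{equation*}
A_{mk+r}(\zeta)=a_k\,A_r(\zeta)
\end{equation*}
for every root of unity $\zeta$ of order $m$, all $k\geq0$, and all $0\leq r<m$.
\end{theorem}

We prove a finer statement, which tracks curve classes and allows $-K_X$ to be split into nef summands. It gives the Dwork congruences for the holomorphic periods attached to Calabi--Yau complete intersections in Fano manifolds as well, see \S\ref{sec:cy}.

The congruences \eqref{eq:dwork} are not a formal consequence of having a Laurent polynomial mirror. All weighted projective spaces have one, and yet the following holds.

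\begin{theorem}\label{thm:sharp}
A weighted projective space which is not canonical violates \eqref{eq:lucas} for every sufficiently large prime $p$.
\end{theorem}

\textbf{Related works.}
For smooth $X$, integrality of $\Gh$ follows from a theorem of Tonkonog \cite{Tonk} if $X$ contains a monotone Lagrangian torus. Extending work of Mandel \cite{Man}, Johnston \cite{Joh} proves it if $|-K_X|$ has a reduced member with log Calabi--Yau complement. To our knowledge, neither hypothesis is known for all Fano manifolds. For orbifolds the second one can fail: the terminal threefold $X_{12,14}\subseteq\PP(2,3,4,5,6,7)$ of \cite{IF} has $-K_X=\mathscr{O}(1)$, which has no sections. Theorem \ref{thm:dwork} applies to it nonetheless.

The Dwork congruences were previously available through explicit formulas for $\Gh$. The main cases are the hypergeometric series of \cite{Dw}, and the constant terms of powers of a Laurent polynomial whose Newton polytope has the origin as its only interior lattice point. The latter is due to Samol--van Straten \cite{SvS} and Mellit--Vlasenko \cite{MV}, see also \cite{BV}.

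Applying Kawasaki's formula to spaces of stable maps, and describing a symmetric stable map as a cyclic cover with trees attached, are ideas of Givental--Tonita \cite{GT}; see \cite{TT} for orbifold targets. For smooth $X$, Proposition \ref{pole at 1} is a case of the confluence theorem of Milanov--Roquefeuil \cite{MR}. The use of a general point constraint to reduce descendants to free curves appears in \cite{Man,Joh}. Jockers--Mayr \cite{JM} explain integrality properties of hypergeometric examples through $K$-theory. Identities like the one in Theorem \ref{thm:qlucas} are known for sums of $q$-factorial ratios \cite{ABDJ}. The passage from $q$-congruences to Gauss and Dwork congruences is also a known device, see \cite{Gor,GZ,Guo} and the work of Kartik--Smirnov \cite{KS} on vertex functions. What we add is the estimate of Lemma \ref{dimension bound} and the resulting factorization for an arbitrary canonical Fano orbifold.

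\section{Spheres with a cyclic symmetry}
\subsection{Preliminaries}
A \emph{Fano orbifold} is a smooth, proper, connected Deligne--Mumford stack $X$ over $\CC$ with trivial generic stabilizer, whose coarse space $|X|$ is projective, and such that $-K_X$ is ample. The locus $X_{\mathrm{reg}}$ of trivial stabilizers is open in both $X$ and $|X|$. If an element $h$ of a stabilizer acts on the tangent space with eigenvalues $e^{2\pi i\theta_j}$, where $0\leq\theta_j<1$, then $\age(h)=\sum\theta_j$.

\begin{definition}
The orbifold $X$ is canonical if $\age(h)\geq1$ for every non-trivial element $h$ of every stabilizer.
\end{definition}

By the Reid--Tai criterion, these are exactly the orbifolds associated with Fano varieties with canonical quotient singularities. Throughout this section, $X$ is a canonical Fano orbifold of positive dimension. We fix a decomposition
\begin{equation}\label{partition}
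-K_X=L_1+\dots+L_N
\end{equation}
into nef line bundles on $X$, such that $L_2,\dots,L_N$ are pulled back from $|X|$. The last condition is empty if $X$ is a manifold or if $N=1$. Theorems \ref{thm:dwork} and \ref{thm:qlucas} only need $N=1$.

A \emph{curve class} $\beta$ is the numerical class of an effective integral $1$-cycle on $|X|$. Its degree is $d_\beta=-K_X\cdot\beta$, and there are finitely many classes of bounded degree. Let $\Gamma$ be the monoid of curve classes on which every line bundle of $X$ has integer degree. For $\beta\in\Gamma$ and $m\geq1$, set
\begin{equation*}
\nu_m(\beta)=\sum_{i=1}^N\left\lfloor\frac{L_i\cdot\beta}{m}\right\rfloor .
\end{equation*}
If $\beta=m\alpha+\delta$ for two curve classes $\alpha$ and $\delta$, our assumptions on \eqref{partition} give
\begin{equation}\label{floor}
\nu_m(\beta)\geq\sum_i\lfloor L_i\cdot\alpha\rfloor=\lfloor d_\alpha\rfloor .
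\end{equation}
If moreover $\alpha\in\Gamma$, then $\delta\in\Gamma$ and $\nu_m(\beta)=d_\alpha+\nu_m(\delta)$.

We use the twisted stable maps of \cite{AV,AGV}. These are representable maps $f:C\to X$ from twisted curves with balanced nodes, whose coarse map $|f|$ is stable. If $C$ has genus $0$, the Riemann--Roch formula \cite[Theorem 7.2.1]{AGV} for a vector bundle $E$ on $C$ reads
\begin{equation}\label{RR}
\chi(C,E)=\mathrm{rk}\,E+\deg E-\sum_y\age_y(E),
\end{equation}
where $y$ ranges over the stacky points which are not nodes.

For $\beta\neq0$, let $\Mb_\beta$ be the stack of genus $0$ twisted stable maps in the class $\beta$ with a single marked point $x$, which is not stacky. By \eqref{RR}, it is empty unless $\beta\in\Gamma$. It has an evaluation map $ev$ to $X$, and a cotangent line $\mathbb{L}$ with $\psi=c_1(\mathbb{L})$. For $o\in X_{\mathrm{reg}}$, we set
\begin{equation*}
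c_\beta=\langle\psi_{d_\beta-2}\pt\rangle_\beta=\int_{[\Mb_\beta]^{\vir}}\psi^{d_\beta-2}ev^*[o],
\qquad a_\beta=c_\beta\prod_{i=1}^N(L_i\cdot\beta)!\,,
\end{equation*}
with $c_0=1$, and $c_\beta=0$ if $d_\beta=1$. When $N=1$, the number $a_d$ is the sum of the $a_\beta$ with $d_\beta=d$. The $K$-theoretic analogue of $c_\beta$ is
\begin{equation*}
K_\beta(q)=\sum_{k\geq0}q^k\,\chi\big(\Mb_\beta,\ \mathscr{O}^{\vir}\otimes\mathbb{L}^k\otimes ev^*[\mathscr{O}_o]\big)\in\ZZ[[q]],
\end{equation*}
where $\mathscr{O}^{\vir}$ is the virtual structure sheaf \cite{Lee}. We put $K_0=1-q$.

Let $\II_\beta$ be the inertia stack of $\Mb_\beta$. Its points $(C,x,f,g)$ are stable maps with an automorphism $g$. It is the disjoint union of finitely many loci $\II_\beta^\eta$, on which $g$ acts on $\mathbb{L}$ by the root of unity $\eta$. We append $(o)$ to the name of a moduli space to denote the fiber over $o$ of evaluation at $x$.

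Let $\Theta$ be the multiplicative characteristic class which sends a line bundle with first Chern class $y$, on which $g$ acts by $\lambda$, to
\begin{equation*}
\frac{y}{1-e^{-y}}\ \text{ if }\lambda=1,\qquad\frac{1}{1-\lambda^{-1}e^{-y}}\ \text{ if }\lambda\neq1.
\end{equation*}
Denote the virtual tangent bundle of $\Mb_\beta$ by $T_\beta$, and set
\begin{equation*}
\xi_\beta=\Theta(T_\beta)\cap[\II_\beta]^{\vir}=\sum_\eta\xi_\beta^\eta\ \in A_*(\II_\beta)\otimes\CC.
\end{equation*}
Kawasaki's formula, which is recalled in the Appendix, gives
\begin{equation}\label{kawasaki}
K_\beta(q)=\sum_\eta\int_{o^!\xi^\eta_\beta}\frac{1}{1-q\eta e^{\psi}}.
\end{equation}
Here the Gysin pullback $o^!\xi_\beta^\eta$ is a cycle class of mixed dimension on $\II^\eta_\beta(o)$. It follows that $K_\beta$ is a rational function, independent of $o$, whose poles are roots of unity.

\subsection{Transversality}
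Let $v:P\to X$ be a non-constant representable map from a smooth twisted curve of genus $0$. We write $d_v$ for its degree, and $\iota(y)=\age_y(v^*TX)$. Because $X$ is canonical, $\iota(y)\geq1$ at every stacky point of $P$. At all other points, $\iota(y)=0$.

The following is the orbifold version of a standard fact about free curves, compare \cite[II.3.11]{Kol}.

\begin{lemma}\label{free}
For each $B>0$, there is a dense open set $X^\circ\subseteq X_{\mathrm{reg}}$ with the following property. Suppose that $d_v\leq B$, that $P$ has at most $B$ stacky points, and that $v(x)\in X^\circ$. Then the deformations of $(P,x,v)$ which fix $v(x)$ are unobstructed, of dimension
\begin{equation}\label{free dimension}
d_v-2+\sum_{y\ \mathrm{stacky}}(1-\iota(y)).
\end{equation}
In particular $d_v\geq2$. If $P=\PP^1$, then $v^*TX$ is globally generated.
\end{lemma}
\begin{proof}
Let $\mathscr{N}$ be the pushforward of $v^*TX/TP$ to $|P|=\PP^1$. The deformations in question have tangent space $H^0(\mathscr{N}(-x))$ and obstruction space $H^1(\mathscr{N}(-x))$. By \eqref{RR}, the number \eqref{free dimension} is $\chi(\mathscr{N}(-x))$.

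The triples $(P,x,v)$ which satisfy the two bounds, with $v(x)\in X_{\mathrm{reg}}$, form a stack of finite type. Consider an irreducible component of the closed locus where $H^1(\mathscr{N}(-x))\neq0$. If evaluation at $x$ were dominant on it, its derivative would be onto at a general point. Then $H^0(\mathscr{N})\to\mathscr{N}|_x$ would be onto. The quotient of $\mathscr{N}$ by its torsion would be a sum of line bundles of non-negative degree, which forces $H^1(\mathscr{N}(-x))=0$. So no such component dominates, and we obtain $X^\circ$ by removing the closures of their images.

The number \eqref{free dimension} is now non-negative, so $d_v\geq2$. If $P=\PP^1$, then $H^1(TP(-x))=0$ as well, and hence $H^1(v^*TX(-x))=0$.
\end{proof}

We will apply this lemma to non-constant maps $v:\PP^1\to|X|$ which meet $X_{\mathrm{reg}}$. Such a map lifts uniquely to a representable map $P\to X$ with $|P|=\PP^1$, where $P$ is the normalization of the main component of $\PP^1\times_{|X|}X$. We use the same letter for the lift. Its formation commutes with \'etale base change on the domain.

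From now on we fix $\beta\in\Gamma\setminus\{0\}$. Choose $B\geq d_\beta$ larger than the number of nodes of any curve in any $\Mb_{\beta'}$ with $d_{\beta'}\leq d_\beta$, and choose $o\in X^\circ$. Everything we prove for $\beta$ then holds for these classes $\beta'$ too, and for any point of $X^\circ$. By Lemma \ref{free}, a connected non-constant subcurve of one of these stable maps has degree at least $2$ as soon as it meets $X^\circ$.

\subsection{Unfolding the tangency}
Rotations act on the coordinates of $\mathrm{Sym}^r(\CC)\cong\CC^r$ with weights $1,\dots,r$. The Koszul complex of the origin, which is the point of full tangency, therefore has character
\begin{equation*}
(q)_r=(1-q)(1-q^2)\cdots(1-q^r).
\end{equation*}
This motivates the following definition.

\begin{definition}
The tangency character of a class $\beta\in\Gamma$ is
\begin{equation*}
A_\beta(q)=\frac{K_\beta(q)}{1-q}\prod_{i=1}^N(q)_{L_i\cdot\beta}\ \in\ZZ[[q]].
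\end{equation*}
\end{definition}

Let $\zeta$ be a root of unity of order $m$, and write $r=mk+r'$ with $0\leq r'<m$. The $\zeta$-invariant unfoldings of the origin consist of $k$ regular $m$-gons and a residual tangency of order $r'$. On characters, this takes the following form.

\begin{lemma}\label{unfolding}
At $q=\zeta e^{-z}$, we have
\begin{equation*}
(q)_r=m^{2k}\,k!\,(\zeta)_{r'}\,z^k+O(z^{k+1}).
\end{equation*}
\end{lemma}
\begin{proof}
The factors $1-q^{mj}$ with $1\leq j\leq k$ contribute $k!(mz)^k$ to leading order. The others tend to $m^k(\zeta)_{r'}$, because $\prod_{j=1}^{m-1}(1-\zeta^j)=m$.
\end{proof}

So the product in the definition of $A_\beta$ vanishes to order $\nu_m(\beta)$ at $\zeta$. We have to compare this zero with the pole of $K_\beta$. Only the term $\eta=\zeta^{-1}$ of \eqref{kawasaki} can be singular at $\zeta$. If $V\subseteq\II_\beta^\eta(o)$ is an integral closed substack of dimension $j$, then at $q=\zeta e^{-z}$,
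\begin{equation}\label{one cycle}
\int_V\frac{1}{1-q\eta e^\psi}=\big(z^{-j-1}+O(1)\big)\int_V\psi^j .
\end{equation}
It remains to understand the substacks on which the top power of $\psi$ is non-zero.

\subsection{Bubbling}
Let $\eta$ have order $m\geq1$, and let $(C,x,f,g)\in\II^\eta_\beta(o)$. The \emph{main component} $C_0$ is the irreducible component containing $x$. The connected components of the closure of $C\setminus C_0$ are the \emph{branches}. By stability, each branch has positive degree.

Since $g$ has finite order, there is a coordinate $w$ on $|C_0|$ in which $x=\infty$ and $g$ is a rotation of order $m$. On the main component, we then have
\begin{equation*}
|f|(w)=v(w^m),\qquad v:\PP^1\to|X|,\quad v(\infty)=o.
\end{equation*}
If $m\geq2$, the branch attached at $w=0$, if there is one, is called the \emph{tail}. Let $\delta$ be its class, with $\delta=0$ if there is no tail or if $m=1$. The remaining branches form $k\geq0$ orbits of size $m$. They are attached above points $y_1,\dots,y_k$ in the domain of $v$. If $\gamma_j$ is the class of one branch above $y_j$, then
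\begin{equation*}
\beta=m\alpha+\delta,\qquad\text{where }\ \alpha=v_*[\PP^1]+\gamma_1+\dots+\gamma_k.
\end{equation*}
We call $(C,x,f,g)$ \emph{principal} if $k=0$ and the lift of $v$ has no stacky points. Note that $k=0$ forces $v$ to be non-constant, and that a principal point has $\alpha\in\Gamma$.

\begin{lemma}\label{psi from main}
Let $V\subseteq\II^\eta_\beta(o)$ be an integral closed substack. There is a proper, generically finite surjection $V'\to V$ from a normal variety with the following property. The coarse main components, marked by $x$ and by their nodes, extend from a dense open set to a family of stable maps to $|X|$ over $V'$. The class $\psi$ of this family at $x$ is the pullback of $\psi$ from $V$.
\end{lemma}
\begin{proof}
After a generically finite cover, the branches of the generic curve can be labelled. The main component and the branches define rational maps to stacks of stable maps to $|X|$. These stacks are proper, so the rational maps become morphisms on a suitable $V'$. Glue the resulting families. We obtain a family of stable maps which agrees generically with the coarse family pulled back from $V$. The two agree everywhere, because the moduli stack is separated and $V'$ is normal. Gluing does not change the cotangent line at $x$.
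\end{proof}

Set $\epsilon=2$ if $m=1$, and $\epsilon=1$ if $m\geq2$. The next lemma is our main estimate.

\begin{lemma}\label{dimension bound}
Let $V\subseteq\II^\eta_\beta(o)$ be an integral closed substack such that $\int_V\psi^{\dim V}\neq0$. Then
\begin{equation*}
\dim V\leq\nu_m(\beta)-\epsilon.
\end{equation*}
If equality holds, then the general point of $V$ is principal and has $d_\alpha=\nu_m(\beta)$. If in addition $m\geq2$, it has $v(0)\in X^\circ$.
\end{lemma}
\begin{proof}
By Lemma \ref{psi from main}, the marked main components vary in a family of dimension $\dim V$. They are determined, up to finitely many choices, by the map $v$ with the marked points $\infty,y_1,\dots,y_k$, and also $y_0=0$ when $m\geq2$. We count the parameters of these data. Put $b_j=d_{\gamma_j}>0$.

Suppose first that $v$ is non-constant. Its lift can only be stacky at the points $y_j$. By Lemma \ref{free}, the number of parameters is at most $d_v-2$ plus one contribution for each $y_j$. A stacky point contributes $1-\iota(y_j)$. Any other point contributes at most $1$, for its position. It contributes $0$ if $v(y_j)\notin X^\circ$, since $v^{-1}(|X|\setminus X^\circ)$ is finite.

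We claim that for $j\geq1$, the contribution of $y_j$ is at most $b_j-1$. The map $w\mapsto w^m$ is \'etale over $y_j$, so $\iota(y_j)$ is the age at the node on the side of $C_0$. The node is balanced, so its two ages add up to an integer. Applying \eqref{RR} to the branch, we get
\begin{equation*}
b_j+\iota(y_j)\in\ZZ.
\end{equation*}
There are three cases.
\begin{itemize}
\item[-] If $y_j$ is stacky, then $\iota(y_j)\geq1$ and $b_j>0$. Hence $b_j+\iota(y_j)\geq2$, which is the claim.
\item[-] If $y_j$ is not stacky and $b_j\geq2$, the contribution is at most $1\leq b_j-1$.
\item[-] If $y_j$ is not stacky and $b_j=1$, the branch does not meet $X^\circ$. The contribution is then $0$.
\end{itemize}
Set $\iota_0=\iota(y_0)$ if $m\geq2$, and $\iota_0=0$ if $m=1$. Adding up the contributions,
\begin{equation}\label{count}
\dim V\leq d_\alpha-\epsilon-k-\iota_0.
\end{equation}

Suppose next that $v$ is constant. Then $k\geq1$, and the marked points have $k-\epsilon$ moduli. Every branch passes through $o$, so $d_\alpha\geq2k$. Thus \eqref{count} holds again, with $\iota_0=0$.

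If the general point of $V$ is not principal, then $k+\iota_0\geq1$. Since $\dim V$ is an integer, \eqref{count} and \eqref{floor} give $\dim V\leq\nu_m(\beta)-\epsilon-1$. If it is principal, they give
\begin{equation*}
\dim V\leq d_\alpha-\epsilon\leq\nu_m(\beta)-\epsilon.
\end{equation*}
The first inequality is strict when $m\geq2$ and $v(0)\notin X^\circ$, because $y_0$ then contributes $0$.
\end{proof}

\begin{corollary}\label{no pole}
Suppose that $m\geq2$ and $\nu_m(\beta)=0$. Then $\II_\beta^\eta(o)$ is empty for every $\eta$ of order $m$ and every $o\in X^\circ$. In particular, $K_\beta$ has no pole at roots of unity of order $m$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{dimension bound} with $V$ a point.
\end{proof}

\subsection{Counting}
We now compute the leading coefficient of each pole of $K_\beta$.

\subsubsection{The pole at $q=1$}
Let $Z_\beta\subseteq\Mb_\beta(o)$ be the closure of the locus of maps with irreducible domain. By Lemma \ref{free}, this locus is unobstructed of dimension $d_\beta-2$.

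\begin{proposition}\label{pole at 1}
If $d_\beta=1$, then $K_\beta=0$. If $d_\beta\geq2$, then
\begin{equation*}
K_\beta(e^{-z})=c_\beta\,z^{1-d_\beta}+O(z^{2-d_\beta})\qquad\text{and}\qquad c_\beta=\int_{Z_\beta}\psi^{d_\beta-2}.
\end{equation*}
\end{proposition}
\begin{proof}
If $d_\beta=1$, then $\Mb_\beta(o)$ is empty. Suppose that $d_\beta\geq2$, and note that $\nu_1(\beta)=d_\beta$. By \eqref{one cycle} and Lemma \ref{dimension bound}, the pole has order at most $d_\beta-1$. Only substacks of dimension $d_\beta-2$ whose general curve is irreducible contribute to the coefficient of $z^{1-d_\beta}$.

On an irreducible curve through $o$, an automorphism with $\eta=1$ is the identity. So we may restrict to the open and closed substack $\Mb_\beta\subseteq\II^1_\beta$. There, the part of $o^!\xi_\beta$ of dimension $d_\beta-2$ is $o^![\Mb_\beta]^{\vir}$. This proves the first formula.

The difference $o^![\Mb_\beta]^{\vir}-[Z_\beta]$ is represented by a cycle of reducible curves. By Lemma \ref{dimension bound}, $\psi^{d_\beta-2}$ vanishes on it. This proves the second formula.
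\end{proof}

\subsubsection{Gluing}
Let $\zeta$ have order $m\geq2$, and set $\eta=\zeta^{-1}$ and $\nu=\nu_m(\beta)$. Assume that $\nu\geq1$. Consider a decomposition
\begin{equation}\label{decomposition}
\beta=m\alpha+\delta,\qquad\alpha,\delta\in\Gamma,\qquad\nu_m(\delta)=0.
\end{equation}
The last condition is equivalent to $d_\alpha=\nu$.

Let $\Mb_{2,\alpha}$ be the stack of stable maps in the class $\alpha$ with two non-stacky marked points. Let $\mathscr{B}_\alpha\subseteq\Mb_{2,\alpha}$ be the open locus of maps $v:(\PP^1,\infty,0)\to X$ which send both marked points to $X^\circ$. By Lemma \ref{free}, it is smooth, both evaluation maps are smooth, and $\mathscr{B}_\alpha(o)$ has pure dimension $\nu-1$.

Let $\mathscr{S}_\alpha$ be the stack of cyclic covers $u(w)=v(w^m)$ of these maps. We equip $u$ with the deck transformation $g$ which acts by $\eta$ on the cotangent line at $\infty$. It acts by $\zeta$ on the cotangent line at $0$. The map $\mathscr{S}_\alpha\to\mathscr{B}_\alpha$ is a $\mu_m$-gerbe, so its degree is $1/m$. Using evaluation at $0$, define
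\begin{equation*}
\mathscr{U}_\alpha=\mathscr{S}_\alpha\times_X\II_\delta\ \text{ if }\delta\neq0,\qquad\mathscr{U}_\alpha=\mathscr{S}_\alpha\ \text{ if }\delta=0.
\end{equation*}
The projection $\rho:\mathscr{U}_\alpha\to\mathscr{S}_\alpha$ is proper. Attaching the tail at $w=0$ defines a gluing map $\mathscr{U}_\alpha\to\II^\eta_\beta$.

\begin{lemma}\label{gluing}
The gluing map is an open embedding. Moreover, the part of $\rho_*\big((o^!\xi_\beta)|_{\mathscr{U}_\alpha(o)}\big)$ of dimension $\nu-1$ is
\begin{equation*}
m^{-\nu}K_\delta(\zeta)\,[\mathscr{S}_\alpha(o)].
\end{equation*}
\end{lemma}
\begin{proof}
Write $v^*TX=\bigoplus\mathscr{O}(l_i)$, with $l_i\geq0$ and $\sum l_i=\nu$. Let $E$ be the sheaf of sections of $u^*TX$ which vanish at $0$. Then $H^1(E)=0$, and $H^0(E)$ has a basis consisting of $w,\dots,w^{ml_i}$ in the $i$-th summand. So $H^0(E)$ is a sum of $\nu$ regular representations of $\mu_m$. The value of $\Theta$ on this representation is
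\begin{equation}\label{regular}
\prod_{j=1}^{m-1}(1-\zeta^j)^{-\nu}=m^{-\nu}.
\end{equation}
Note also that every $g$-invariant deformation of $u$ descends through $w\mapsto w^m$, because the two fixed points map to $X_{\mathrm{reg}}$.

Suppose that $\delta=0$. Then $\Mb_\beta$ is unobstructed at $u$, and $\mathscr{S}_\alpha$ is open in $\II_\beta^\eta$. We have $T_\beta=H^0(u^*TX)-H^0(T\PP^1(-\infty))$. Its moving part is that of $H^0(E)$, minus the line $T_0\PP^1$. By \eqref{regular}, the constant term of $\Theta(T_\beta)$ is $m^{-\nu}(1-\zeta)=m^{-\nu}K_0(\zeta)$, as required.

Now suppose that $\delta\neq0$. Let $(C',y)$ be the tail, and let $\eta'$ be the eigenvalue of $g$ on $T^*_yC'$. Since $v(0)\in X^\circ$, Corollary \ref{no pole} shows that $\eta'$ does not have order $m$. The smoothing parameter of the node therefore has eigenvalue $\zeta\eta'\neq1$. Locally, the inertia stack is the fixed scheme of $g$ in a chart of $\Mb_\beta$, so this parameter vanishes on it. Every equivariant deformation of the glued curve thus splits uniquely into equivariant deformations of $u$ and of the tail. Hence the gluing map is an open embedding.

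Let $\pi:\mathscr{U}_\alpha\to\II_\delta$ be the projection. It is a base change of the smooth map $\mathscr{S}_\alpha\to X$. Consider the exact sequence
\begin{equation*}
0\to E\to f^*TX\to f^*TX|_{C'}\to0.
\end{equation*}
Together with the corresponding comparison for deformations of the domains, it gives
\begin{equation*}
T_\beta=\pi^*T_\delta+R,\qquad R=H^0(E)-\CC+T_0\PP^1\otimes T_yC'.
\end{equation*}
Here $\CC$ is spanned by $w\partial_w$, and the last term smooths the node. The last term is moving and $H^1(E)=0$. So on fixed parts, restriction to the tail is a map of tangent-obstruction complexes whose fiber is the vector bundle $H^0(E)^{\mu_m}/\CC$. This is the relative tangent bundle of $\pi$. The two obstruction theories are therefore compatible over $\mathscr{S}_\alpha\to X$, and \cite[Proposition 5.10]{BF} gives $[\mathscr{U}_\alpha]^{\vir}=\pi^*[\II_\delta]^{\vir}$. Consequently,
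\begin{equation*}
\xi_\beta|_{\mathscr{U}_\alpha}=\Theta(R)\cap\pi^*\xi_\delta.
\end{equation*}

The multiplicity of a component of $\mathscr{S}_\alpha(o)$ in the pushforward is the degree of the Gysin restriction to a fiber of $\rho$. The fiber over $u$ is $\II_\delta(o')$, where $o'=u(0)$. On this fiber, $\pi^*\xi_\delta$ restricts to $(o')^!\xi_\delta$, and the bundles $H^0(E)$ and $T_0\PP^1$ are constant. By \eqref{regular} and \eqref{kawasaki}, the multiplicity is
\begin{equation*}
\sum_{\eta'}\int_{(o')^!\xi_\delta^{\eta'}}\frac{m^{-\nu}}{1-\zeta\eta'e^{\psi}}=m^{-\nu}K_\delta(\zeta).\qedhere
\end{equation*}
\end{proof}

\subsubsection{The pole at $q=\zeta$}
We keep the assumptions $m\geq2$ and $\nu\geq1$.

\begin{proposition}\label{pole at zeta}
Summing over the decompositions \eqref{decomposition}, we have
\begin{equation*}
K_\beta(\zeta e^{-z})=m^{-2\nu}z^{-\nu}\sum_{\alpha,\delta}c_\alpha K_\delta(\zeta)+O(z^{1-\nu}).
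\end{equation*}
\end{proposition}
\begin{proof}
Represent the part of $o^!\xi^\eta_\beta$ of dimension $\nu-1$ by a cycle $\sum n_V[V]$. By \eqref{one cycle} and Lemma \ref{dimension bound}, the pole has order at most $\nu$, and the coefficient of $z^{-\nu}$ is $\sum n_V\int_V\psi^{\nu-1}$. The same lemma shows that the term of $V$ vanishes unless $V$ meets one of the disjoint open sets $\mathscr{U}_\alpha$. If $\nu=1$, these sets are empty and $c_\alpha=0$, so we may assume that $\nu\geq2$.

Let $V$ meet $\mathscr{U}_\alpha$. Choose $V'$ as in Lemma \ref{psi from main}, such that the maps $v$ extend to a morphism $V'\to\Mb_{2,\alpha}$. After replacing $V'$ by a further cover, the cyclic covers $w\mapsto w^m$ extend to admissible covers of the coarse domains. This is the properness of twisted stable maps to $|X|\times B\mu_m$, see \cite{AV}. In each fiber, the chain joining the two marked points is covered cyclically, and the other trees are copied $m$ times. These covers are stable maps. Since $m\geq2$, they remain stable if the second marked point is forgotten. By separatedness, they form the family of main components of Lemma \ref{psi from main}. Hence $m\psi=\psi_1$ on $V'$, where $\psi_1$ is the cotangent class at the first point of $\Mb_{2,\alpha}$.

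It follows that $\int_V\psi^{\nu-1}$ is $m^{1-\nu}$ times the integral of $\psi_1^{\nu-1}$ over the closure of the pushforward of $[V\cap\mathscr{U}_\alpha]$ to $\mathscr{B}_\alpha(o)$. We add these up using Lemma \ref{gluing}. That lemma is an identity of cycles, since $\nu-1$ is the dimension of $\mathscr{S}_\alpha(o)$. The substacks which meet $\mathscr{U}_\alpha$ therefore contribute
\begin{equation*}
m^{1-\nu}\cdot\frac1m\cdot m^{-\nu}K_\delta(\zeta)\int_{\overline{\mathscr{B}_\alpha(o)}}\psi_1^{\nu-1}.
\end{equation*}
Finally, $\overline{\mathscr{B}_\alpha(o)}$ is the universal curve over $Z_\alpha$. As in the proof of the string equation, $\psi_1^{\nu-1}$ pushes forward to $\psi^{\nu-2}$. So the integral is $c_\alpha$ by Proposition \ref{pole at 1}.
\end{proof}

We can now state the main technical result.

\begin{theorem}\label{main}
Let $X$ be a canonical Fano orbifold with a decomposition \eqref{partition}, and let $\beta\in\Gamma$. Then $A_\beta\in\ZZ[q]$ and $A_\beta(1)=a_\beta$. For every root of unity $\zeta$ of order $m$,
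\begin{equation}\label{main formula}
A_\beta(\zeta)=\sum_{\substack{\alpha,\delta\in\Gamma,\ m\alpha+\delta=\beta\\ L_i\cdot\delta<m\ \text{for all }i}}a_\alpha\,A_\delta(\zeta).
\end{equation}
\end{theorem}
\begin{proof}
We have $A_0=1$, so assume that $\beta\neq0$. By Proposition \ref{pole at 1} and Lemma \ref{unfolding}, $A_\beta$ is regular at $q=1$ with value $a_\beta$. This is also the case $m=1$ of \eqref{main formula}.

Let $m\geq2$. If $\nu_m(\beta)=0$, then $A_\beta$ is regular at $\zeta$ by Corollary \ref{no pole}, and the only term in \eqref{main formula} is $\alpha=0$. Otherwise, for any decomposition \eqref{decomposition}, the quotient and remainder of $L_i\cdot\beta$ by $m$ are $L_i\cdot\alpha$ and $L_i\cdot\delta$. Lemma \ref{unfolding} shows that $\prod_i(q)_{L_i\cdot\beta}$ vanishes to order $\nu$, with leading term
\begin{equation*}
m^{2\nu}z^\nu\prod_i(L_i\cdot\alpha)!\,(\zeta)_{L_i\cdot\delta}.
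\end{equation*}
Multiplying by the expansion in Proposition \ref{pole at zeta}, we see that $A_\beta$ is regular at $\zeta$ and satisfies \eqref{main formula}. Both sides are zero if there is no decomposition.

The rational function $A_\beta$ thus has no poles in $\CC$, so it is a polynomial. Its coefficients are integers by definition.
\end{proof}

Theorem \ref{thm:qlucas} follows by taking $N=1$ and $A_d=\sum_{d_\beta=d}A_\beta$.

\section{Congruences and examples}
\subsection{Gauss and Dwork congruences}
We keep the assumptions of Theorem \ref{main}. It shows that the $a_\beta$ are integers. Consider the series
\begin{equation*}
F(Q)=\sum_{\beta\in\Gamma}a_\beta Q^\beta,\qquad\mathscr{F}(q,Q)=\sum_{\beta\in\Gamma}A_\beta(q)Q^\beta.
\end{equation*}
Let $H$ be a nef line bundle on $X$ such that $L_i-H$ is nef for some $i$. A subscript $<M$ restricts the sum to the classes with $H\cdot\beta<M$. The substitution $Q\mapsto Q^m$ sends $Q^\beta$ to $Q^{m\beta}$, and is performed after truncating. We set $a_\gamma=0$ for $\gamma\notin\Gamma$.

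\begin{theorem}\label{general dwork}
Let $p$ be a prime and $s\geq1$.
\begin{itemize}
\item[(i)] If $p^s$ divides every $L_i\cdot\beta$, then $a_\beta\equiv a_{\beta/p}\pmod{p^s}$.
\item[(ii)] If $M$ is a positive multiple of $p^s$, then
\begin{equation*}
F(Q)\,F_{<M/p}(Q^p)\equiv F_{<M}(Q)\,F(Q^p)\pmod{p^s}.
\end{equation*}
\end{itemize}
\end{theorem}
\begin{proof}
Suppose that a polynomial in $\ZZ[q]$ vanishes at all roots of unity of orders $p,\dots,p^s$. Then it is divisible in $\ZZ[q]$ by $1+q+\dots+q^{p^s-1}$, so its value at $1$ is divisible by $p^s$. Let $\zeta$ be one of these roots, and let $m$ be its order. Then $\zeta^p$ has order $m/p$.

(i) In \eqref{main formula}, each $L_i\cdot\delta$ is a multiple of $m$, so $\delta=0$. Hence $A_\beta(\zeta)=a_{\beta/m}$. If $\beta/p\notin\Gamma$, this is zero and we are done. Otherwise, the same reasoning gives $A_{\beta/p}(\zeta^p)=a_{\beta/m}$, and we use the polynomial $A_\beta(q)-A_{\beta/p}(q^p)$.

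(ii) Let $P_\zeta(Q)=\sum_{\nu_m(\delta)=0}A_\delta(\zeta)Q^\delta$. The classes in this sum satisfy $0\leq H\cdot\delta<m$. So $H\cdot(m\alpha+\delta)<M$ if and only if $H\cdot\alpha<M/m$. Applying \eqref{main formula} to $\zeta$ and to $\zeta^p$, we get
\begin{align*}
\mathscr{F}(\zeta,Q)&=P_\zeta(Q)F(Q^m),&\mathscr{F}_{<M}(\zeta,Q)&=P_\zeta(Q)F_{<M/m}(Q^m),\\
\mathscr{F}(\zeta^p,Q^p)&=P_{\zeta^p}(Q^p)F(Q^m),&\mathscr{F}_{<M/p}(\zeta^p,Q^p)&=P_{\zeta^p}(Q^p)F_{<M/m}(Q^m).
\end{align*}
Therefore the coefficient of each $Q^\beta$ in
\begin{equation*}
\mathscr{F}(q,Q)\,\mathscr{F}_{<M/p}(q^p,Q^p)-\mathscr{F}_{<M}(q,Q)\,\mathscr{F}(q^p,Q^p)
\end{equation*}
is a polynomial in $\ZZ[q]$ which vanishes at $\zeta$. Now set $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dwork}]
Take $N=1$ and $H=L_1=-K_X$, and substitute $Q^\beta\mapsto t^{d_\beta}$. The denominators in \eqref{eq:dwork} have constant term $1$, so they are units of $\ZZ[[t]]$.
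\end{proof}

\subsection{Unit roots and formal groups}
For the hypergeometric families of \cite{Dw}, the left side of \eqref{eq:dwork} continues $p$-adically to the ordinary locus, where it computes the unit root of Frobenius. Calabi--Yau hypersurfaces also carry Artin--Mazur formal groups, whose logarithms were computed by Stienstra \cite{Sti}. Theorem \ref{thm:dwork} produces analogues of both objects from $X$ alone. The deductions are standard, see \cite{Dw,Vla}.

\begin{corollary}
Let $X$ be a canonical Fano orbifold.
\begin{itemize}
\item[(i)] For every prime $p$, the series $\lambda_p=\Gh(t)/\Gh(t^p)$ lies in the $p$-adic completion of $\ZZ[t,1/\Gh_{<p}(t)]$.
\item[(ii)] Let $\ell(x)=\sum_{M\geq1}\Gh_{<M}(t)\,x^M/M$. Then the formal group law $\ell^{-1}(\ell(x)+\ell(y))$ has coefficients in $\ZZ[t]$.
\end{itemize}
\end{corollary}
\begin{proof}
(i) By \eqref{eq:lucas}, the polynomial $\Gh_{<p^{s-1}}(t^p)$ is congruent modulo $p$ to a power of $\Gh_{<p}(t)$. It is therefore a unit of the completion. Modulo $p^s$, the completion embeds in $(\ZZ/p^s)[[t]]$. So the right sides of \eqref{eq:dwork}, for $M=p^s$, form a Cauchy sequence in it, whose limit is $\lambda_p$.

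(ii) Let $\sigma$ be the endomorphism $t\mapsto t^p$ of $\ZZ_p[[t]]$. If $p$ divides $M$, the coefficient of $x^M$ in $\ell(x)-p^{-1}\lambda_p\,(\sigma\ell)(x^p)$ is
\begin{equation*}
\frac1M\big(\Gh_{<M}(t)-\lambda_p\,\Gh_{<M/p}(t^p)\big).
\end{equation*}
It lies in $\ZZ_p[[t]]$ by \eqref{eq:dwork}, and the other coefficients clearly do. By Lemma \ref{hazewinkel}, the group law has coefficients in $\ZZ_p[[t]]$ for every $p$. They also lie in $\mathbb{Q}[t]$.
\end{proof}

\subsection{Calabi--Yau complete intersections}\label{sec:cy}
Let $X$ be a Fano manifold, and let $Y\subseteq X$ be cut out by sections of $L_1,\dots,L_N$. Then $F$ is the leading term of the hypergeometric modification of the $J$-function which computes the genus $0$ invariants of $Y$, see \cite{CG}. It plays the role of the holomorphic period of the mirror of $Y$. In the one-parameter case, Theorem \ref{general dwork} reads as follows.

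\begin{corollary}
Let $X$ be a Fano manifold with $-K_X=(l_1+\dots+l_N)H$, where $H$ is a line bundle and the $l_i$ are positive integers. Then the series
\begin{equation*}
\sum_{k\geq0}(l_1k)!\cdots(l_Nk)!\sum_{H\cdot\beta=k}c_\beta\,t^k
\end{equation*}
has integer coefficients, and satisfies the congruences \eqref{eq:dwork} and \eqref{eq:lucas}.
\end{corollary}
\begin{proof}
Take $L_i=l_iH$ and substitute $Q^\beta\mapsto t^{H\cdot\beta}$.
\end{proof}

For $X=\PP^n$, this recovers Dwork's congruences for $(l_1k)!\cdots(l_Nk)!/k!^{n+1}$. It applies equally to complete intersections in every homogeneous space $G/P$ of Picard rank $1$, with no formula for the $c_\beta$ required.

\subsection{Weighted projective spaces}
Let $X$ be the stack $\PP(w_0,\dots,w_n)$, with $\gcd(w_i)=1$, and set $h=\sum w_i$. By the formula for the $J$-function in \cite{CCLT},
\begin{equation}\label{wps}
\Gh(t)=\sum_{j\geq0}\frac{(hj)!}{(w_0j)!\cdots(w_nj)!}\,t^{hj}.
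\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The non-trivial elements of the stabilizers are the numbers $e^{2\pi i\theta}$, where $0<\theta<1$ and some $w_i\theta$ is an integer. The age is the sum of the fractional parts $\{w_i\theta\}$. Since $X$ is not canonical, we can choose $\theta$ of age less than $1$.

Let $p$ be a large prime and $j=\lceil p\theta\rceil$. Then $w_ij=pk_i+r_i$, where
\begin{equation*}
k_i=\lfloor w_i\theta\rfloor,\qquad r_i=p\{w_i\theta\}+w_i(j-p\theta)\geq0.
\end{equation*}
Set $k=\sum k_i$ and $r=\sum r_i$, so that $hj=pk+r$. For large $p$, we have $r<p$ and $1\leq k<h<p$. So no carries occur when the numbers $w_ij$ are added in base $p$. By Kummer's theorem, the multinomial coefficient $a_{pk+r}$ is prime to $p$. But $a_k=0$, because $0<k<h$.
\end{proof}

\begin{example}
The plane $\PP(1,1,3)$ has a single stacky point, with an element of age $2/3$. Here $a_5=20$ and $a_1=a_2=0$, so \eqref{eq:lucas} already fails for $p=3$.
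\end{example}

\subsection{Super-potentials}
Let $L$ be a monotone Lagrangian torus in a Fano manifold, with super-potential $W_L$. By \cite{Tonk}, the constant term of $W_L^d$ is $a_d$ for all $d\geq2$. Theorem \ref{thm:dwork} therefore constrains $W_L$, however many interior lattice points its Newton polytope has.

\begin{corollary}
Suppose that $\PP(1,w_1,\dots,w_n)$ is not canonical, and let
\begin{equation*}
W=x_1+\dots+x_n+x_1^{-w_1}\cdots x_n^{-w_n}.
\end{equation*}
Then neither $W$ nor any of its mutations is the super-potential of a monotone Lagrangian torus in a Fano manifold.
\end{corollary}
\begin{proof}
The constant terms of the powers of $W$ are the coefficients of \eqref{wps}, and mutations preserve them. Now compare Theorems \ref{thm:dwork} and \ref{thm:sharp}.
\end{proof}

\section{Appendix}
We record here two results from the literature, in the form in which they were used.

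\subsection{Kawasaki's formula}
Let $\mathscr{M}$ be a proper Deligne--Mumford quotient stack over $\CC$ with projective coarse space. Suppose that it has a perfect obstruction theory, with virtual tangent bundle $T$. The fixed part of the obstruction theory defines a virtual class on the inertia stack $\II$. A vector bundle $E$ on $\mathscr{M}$ splits over $\II$ into eigenbundles $E_\lambda$ of the tautological automorphism.

\begin{theorem}[\cite{To}, see also \cite{RS}]
For every $E\in K^0(\mathscr{M})$,
\begin{equation*}
\chi(\mathscr{M},\mathscr{O}^{\vir}\otimes E)=\int_{[\II]^{\vir}}\Theta(T)\sum_\lambda\lambda\,\mathrm{ch}(E_\lambda).
\end{equation*}
\end{theorem}

The cited proofs use an embedding into a smooth proper stack and a global resolution of the obstruction theory. Both exist under our assumptions by \cite[\S5]{Kre}.

The stack $\Mb_\beta$ is proper with projective coarse space by \cite{AV}, and it has a perfect obstruction theory by \cite{AGV}. It is a quotient stack by \cite{AGOT}, since $X$ is the quotient of its frame bundle. Take $E=\mathbb{L}^k\otimes ev^*[\mathscr{O}_o]$. On the components of $\II_\beta$ where $g$ maps to a non-trivial stabilizer element of $X$, evaluation misses $o$, and so $ev^*[\mathscr{O}_o]=0$. On the other components, $g$ acts trivially on $ev^*[\mathscr{O}_o]$, whose Chern character is $ev^*[o]$. Summing over $k$ gives \eqref{kawasaki}.

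\subsection{The functional equation lemma}
\begin{lemma}[{\cite[\S2.2]{Haz}}]\label{hazewinkel}
Let $R$ be a torsion-free $\ZZ_p$-algebra with an endomorphism $\sigma$ such that $\sigma(r)\equiv r^p\pmod{pR}$ for all $r$. Let $\ell(x)=x+\cdots$ be a power series over $R[1/p]$. Suppose that, for some $\lambda\in R$,
\begin{equation*}
\ell(x)-p^{-1}\lambda\,(\sigma\ell)(x^p)\in R[[x]],
\end{equation*}
where $\sigma$ acts on coefficients. Then $\ell^{-1}(\ell(x)+\ell(y))\in R[[x,y]]$.
\end{lemma}

\end{document}
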